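# The Mumford–Tate Conjecture for Monodromy Groups of Odd Orthogonal Type

Claude

*Autonomous unpublished manuscript*

**ABSTRACT.** We prove the Mumford–Tate conjecture for every abelian variety over a number field whose $\ell$-adic monodromy group, for one prime $\ell$, has only simple factors of the types $B_m$, $m\ge1$. No assumption is made on the Hodge structure, the endomorphisms or the reduction. More generally, a factor of type $B_m$ of the monodromy group never projects nontrivially into a larger simple factor of the Mumford–Tate group.

*Mathematics Subject Classification (2020)*: 11G10, 11F80, 14G35, 14K15.

## §1. Introduction

Let $\ell$ be a prime. Let $A$ be an abelian variety over a number field $K\subset\mathbb C$ and let $V:=H_1(A(\mathbb C),\mathbb Q)$. The Tate module of $A$ gives a representation
$$\rho:\operatorname{Gal}(\bar K/K)\to GL(V\otimes\mathbb Q_\ell).$$
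Let $G$ be the identity component of the Zariski closure of its image. Let $M\subset GL(V)$ be the Mumford–Tate group of $A$. Let $\mathfrak g\subset\mathfrak m$ be the Lie algebras of $G$ and $M$ over $\bar{\mathbb Q}_\ell$. The Mumford–Tate conjecture asserts that $G=M_{\mathbb Q_\ell}$.

**1.1. Surjectivity.** With abelian varieties in view, Vasiu [27] gave criteria which reduce the surjectivity of a representation onto the integral points of a semisimple group to a check modulo $\ell$ or $4$. These criteria take the target group as given. For $\rho$ the expected target is $M(\mathbb Z_\ell)$, and the Mumford–Tate conjecture is exactly what is missing. Indeed, suppose it holds for $A$. By Cadoret and Moonen [4, Theorem A], after a finite extension of $K$ the index of $\operatorname{Im}(\rho)$ in $M(\mathbb Z_\ell)$ is bounded independently of $\ell$. Moreover, for almost all $\ell$ the image contains the commutator subgroup and the homotheties.

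**1.2. The problem.** By Faltings, $G$ and $M$ have the same commutant. The classical method lists the subgroups of $M$ which have this commutant and are generated by suitable cocharacters. It fails when a proper subgroup on the list is itself the Mumford–Tate group of some other abelian variety. Examples are Mumford's $SL_2^3\to Sp_8$ [21], as well as $Sp_4^3\to Sp_{64}$ and $\operatorname{Spin}_{13}\to Sp_{64}$. In such cases one must prove that a Galois invariant tensor of degree greater than $2$ is a Hodge tensor. We do this for all odd orthogonal factors. Below, $B_1=A_1$ and $B_2=C_2$.

**1.3. Main Theorem.**

**a)** *Let $\mathfrak b$ be a simple ideal of $\mathfrak g$ of type $B_m$, $m\ge1$. The projection of $\mathfrak b$ to any simple ideal of $\mathfrak m$ is either zero or an isomorphism.*

**b)** *Suppose that every simple ideal of $\mathfrak g$ is of type $B_m$ for some $m\ge1$. Then the Mumford–Tate conjecture holds for $A$, at all primes.*

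**1.3.1. Corollary.** *The Mumford–Tate conjecture holds for $A$ in each of the following cases:*

**a)** *$\operatorname{End}(A_{\bar K})=\mathbb Z$ and the semisimple rank of $G$ has its least possible value $\log_2(2\dim A)$;*

**b)** *$\operatorname{End}(A_{\bar K})=\mathbb Z$ and $2\dim A=2^t$, where $t$ is either a prime congruent to $3$ mod $4$ or twice an odd prime (so $\dim A=4,32,64,512,1024,\dots$);*

**c)** *$\dim A\le5$.*

Pink [24] proved the conjecture when $\operatorname{End}(A_{\bar K})=\mathbb Z$ and $2\dim A$ avoids an explicit set. All the dimensions in 1.3.1 b) fall in that set. Vasiu [28] proved the conjecture when the simple factors of $M$ are of type $B$, among other types. His hypothesis is on the larger group $M$ and ours is on the smaller group $G$; we deduce 1.3 b) from 1.3 a) and his theorem. In dimension at most $5$, the case left open by [20] and [15] is that of a fourfold factor with endomorphism ring $\mathbb Z$ (see [6]; the survey [5] reports an announcement by Zhao on fourfolds, which we do not use). We do not prove the conjecture in general. Our argument needs a zero weight in the standard representation, and it says nothing about factors of the other types.

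**1.4. On the proof of 1.3.** The standard representation $U$ of $\mathfrak b$ sits inside $\operatorname{End}(V)\otimes\bar{\mathbb Q}_\ell$. As its dimension is odd, a Frobenius element fixes a vector $u\in U$. This vector is an endomorphism of the reduction of $A$.

In §3 we add a large definite quadratic space of dimension $n$ to $U$. The $\ell$-adic group $H=\operatorname{Spin}(U\perp\text{this space})$ acts on the Tate module of an auxiliary abelian variety, whose dimension is exponential in $n$. The group $\operatorname{Spin}_n$ acts on this abelian variety up to isogeny. Because of $u$, the larger group $\operatorname{Spin}_{n+1}$ acts on its reduction. So very many points of the Hecke orbit under $H$ fall into the same $p$-adic disc, and in §4 we show that they are well distributed there.

In §5 we construct a form which vanishes on one finite layer of the orbit. A $p$-adic Schwarz lemma forces it to vanish on most of each later layer. This confines much of the orbit to a subvariety of dimension $O(n^2)$. In §6 we show that this is possible only if the Hodge structure respects $U$.

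Several ideas are borrowed.

- The Clifford construction is that of Kuga–Satake [8]. Enlarging the quadratic space is a device used, for instance, in [16].
- The extra Tate class in odd dimension is familiar from K3 surfaces [7].
- Transcendence methods were applied to the isogeny theorem in [17] and [3]. Recently Xie and Yang [29] deduced that theorem from Tate's theorem by working at one finite place.
- The use of a spectral gap in §4 follows [10]; see also [11].

## §2. Preliminaries

In 2.1 and 2.2 we fix conventions and state the results we quote. In 2.3 and 2.4 we give the Diophantine tools.

**2.1. Notations and conventions.** We write $\operatorname{Gal}(K)$ for $\operatorname{Gal}(\bar K/K)$ and give it the Haar probability measure. For a quadratic form $q$ let $\langle x,y\rangle:=q(x+y)-q(x)-q(y)$. In the Clifford algebra, $x^2=q(x)$. A *hyperbolic pair* consists of isotropic vectors $f,f'$ with $\langle f,f'\rangle=1$.

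A lattice over the integers of an $\ell$-adic field is *unimodular* if $q$ is integral on it and $\langle\,,\rangle$ is perfect. If its rank is $t$, it contains $\lfloor t/2\rfloor-1$ mutually orthogonal hyperbolic pairs. If $P$ is a primitive nondegenerate sublattice of it with orthogonal complement $P'$, then $P^\vee/P\cong P'^\vee/P'$. See [23] for these facts and for Witt's theorem, spinor norms and maximal lattices.

**2.2. Quoted results.** Let $\mathcal A_d$ be the coarse moduli scheme of principally polarized abelian varieties of dimension $d$.

**a)** The group $G$ is a reductive subgroup of $M_{\mathbb Q_\ell}$, and both have commutant $\operatorname{End}(A_{\bar K})\otimes\mathbb Q_\ell$. The simple ideals of $\mathfrak g$ are classical, and their nontrivial irreducible submodules in $V\otimes\bar{\mathbb Q}_\ell$ are minuscule. If the conjecture holds for one prime, it holds for all. These results of Borovoi, Deligne, Piatetski-Shapiro, Faltings, Pink, Larsen and Tankeev are collected in [28, 1.1.2–1.1.9].

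**b)** The conjecture holds if each simple ideal of $\mathfrak m$ is of type $B_m$ for some $m\geq 1$ ([28, Theorem 1.3.4], with Example 1.3.5 (iv) there for $m=1$).

**c)** An irreducible subvariety $W$ of $\mathcal A_{d,\mathbb C}$ which contains a Zariski dense subset of one Hecke orbit is weakly special (Richard and Yafaev [26, Theorem 1.3]). Let $\Omega$ be an irreducible component of the inverse image of such a $W$ in the Siegel space, and let $Q$ be its generic Mumford–Tate group. Then $Q^{\rm ad}=Q_1\times Q_2$, where $Q_1$ has no $\mathbb Q$-factor compact over $\mathbb R$, the symmetric domain of $Q_1$ is $\Omega$, and the Mumford–Tate group of each point of $\Omega$ surjects onto $Q_2$ [19].

**d)** Let $F$ be a finite extension of $\mathbb Q_\ell$. By property (T), there is a symmetric, compactly supported probability measure $\omega$ on $SL_3(F)$ which acts with norm at most $1/2$ on every unitary representation without nonzero invariant vectors [1, §1.4 and §6.2]. In a unitary representation of the $F$-points of the spin group of a space of dimension at least $5$, a vector fixed by a noncompact closed subgroup is fixed by the whole group (Howe–Moore [14]). We also use strong approximation and the compactness of arithmetic quotients of anisotropic groups [25].

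**2.3. Lemma.** *Let $\Phi=\sum b_\alpha t^\alpha$ be a power series in $D$ variables over a complete extension of $\mathbb Q_p$, with $|b_\alpha|\le p^{-|\alpha|}$. Let $\eta>0$. Suppose that the zeros of $\Phi$ in $\mathbb Z_p^D$ meet at least $\eta p^{eD}$ classes mod $p^e$. Then $|\Phi|\le p^{-\eta p^e}$ on $\mathbb Z_p^D$.*

*Proof:* We follow Oesterlé [22]. For a nonzero series $\Phi$ whose coefficients tend to $0$, let $\deg\Phi$ be the largest $|\alpha|$ for which $|b_\alpha|$ is maximal. We claim that its zeros meet at most $p^{e(D-1)}\deg\Phi$ classes mod $p^e$.

For $e=0$ this holds because a series of degree $0$ has no zeros. For the inductive step, scale $\Phi$ so that its reduction is a nonzero polynomial, of degree $\deg\Phi$. Let $m_a$ be the multiplicity of this polynomial at $a\in\mathbb F_p^D$. If $\tilde a$ lifts $a$, then $\deg\Phi(\tilde a+pt)\le m_a$. The Schwartz–Zippel lemma with multiplicities [9] gives $\sum_a m_a\le p^{D-1}\deg\Phi$. The claim follows by induction.

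So a nonzero $\Phi$ as in the Lemma has $\deg\Phi\ge\eta p^e$. Finally, $|\Phi|\le\max|b_\alpha|\le p^{-\deg\Phi}$. ∎

**2.4. Heights.** We embed $\mathcal A_d$ in a projective space $\mathbb P^{d'}_{\mathbb Z}$ by modular forms [13]. Let $\operatorname{ht}$ be the absolute logarithmic height of points and of forms. Suppose that $y\in\mathcal A_d(\bar K)$ is related to a fixed point by an isogeny of degree $\delta$. Comparison with the Faltings height [12] gives $\operatorname{ht}(y)\ll1+\log\delta$.

Let $s$ be a nonzero form of degree $N$ over $K$. Let $w$ be a place of $\bar K$ above $p$, with $|p|_w=1/p$. Using maximum norms, put $\|s(y)\|_w:=|s(y)|_w/(|s|_w|y|_w^N)\le1$. If $s(y)\ne0$, the product formula gives
$$\int_{\operatorname{Gal}(K)}-\log\|s(\sigma y)\|_w\,d\sigma\le[K:\mathbb Q]\big(\operatorname{ht}(s)+N\operatorname{ht}(y)+Nd'\big).\tag{1}$$

**2.4.1. Lemma.** *Let $Z\subset\mathbb P^{d'}(\bar K)$ be a nonempty finite Galois stable set of points of height at most $h\ge1$. There is a set $\mathcal F$ of forms of degree $N$ over $K$ which vanish on $Z$, have height $\ll_{K,d'}Nh$, and span a subspace of codimension less than $2|Z|$ in the space of all forms of degree $N$.*

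*Proof:* Fix any $2|Z|$ monomials of degree $N$. Their linear combinations which vanish on $Z$ form a $K$-vector space of dimension at least $|Z|$ and of height at most $|Z|(Nh+Nd')$. By [2], it contains a nonzero form of height $\ll Nh$. Let $\mathcal F$ consist of one such form for each choice of monomials. If the span of $\mathcal F$ had codimension at least $2|Z|$, it would meet the span of some $2|Z|$ monomials trivially. This is impossible. ∎

## §3. The auxiliary abelian varieties

Until 6.3 we fix $\mathfrak b$ as in 1.3 a) and put $r:=2m+1$. In 3.1 and 3.2 we find endomorphisms of reductions of $A$ in the standard representation of $\mathfrak b$. In 3.3 to 3.5 we construct a family of points of $\mathcal A_d$. In 3.6 we describe it $p$-adically.

**3.1. The space $U$.** We fix a polarization of $A$, with adjoint involution $\dagger$. We enlarge $K$ so that $\operatorname{Im}(\rho)\subset G(\mathbb Q_\ell)$ and all endomorphisms of $A_{\bar K}$ are defined over $K$.

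The only minuscule representation of $\mathfrak b$ is the spin representation $\Sigma$. So
$$V\otimes\bar{\mathbb Q}_\ell=(\Sigma\otimes V')\oplus V_0,$$
with $\mathfrak b$ acting trivially on $V'$ and $V_0$. Let $\Pi$ be the projector on the first summand. It commutes with $G$ and lies in the algebra generated by $\mathfrak b$. By 2.2 a), it is a central idempotent of $\operatorname{End}(A)\otimes\bar{\mathbb Q}_\ell$. As $\Pi^\dagger=\Pi$, it is defined over a totally real number field.

Clifford multiplication embeds the standard representation of $\mathfrak b$ as a subspace $U\subset\operatorname{End}(\Sigma)$ of dimension $r$. We let $U$ act by zero on $V_0$. The group $G$ normalizes $U$ and acts irreducibly on it. The commutators of elements of $U$ span $\mathfrak b$. The product of an orthogonal basis of $U$ is a nonzero multiple of $\Pi$.

The $\mathfrak b$-module $\operatorname{End}(\Sigma)=\bigoplus_{\nu\le m}\wedge^\nu U$ is multiplicity free, so $\dagger$ acts on $U$ by a sign $\varepsilon$. We define a nondegenerate quadratic form $q$ on $U$ by
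$$u^\dagger=\varepsilon u,\qquad u^2=\varepsilon q(u)\Pi.$$

For a place $w\nmid\ell$ of $\bar K$ of good reduction, let $A_w$ be the reduction of $A$ over the residue field of $w$. We identify the $\ell$-adic Tate modules of $A$ and $A_w$.

**3.2. Lemma.** *There are an odd prime $p\ne\ell$, places $w_1,\dots,w_r$ of good reduction above $p$, a totally real number field $E\subset\bar{\mathbb Q}_\ell$, and a basis $u_1,\dots,u_r$ of $U$ such that $u_i\in\operatorname{End}(A_{w_i})\otimes E$ and $q(u_1)=\dots=q(u_r)$ is a totally positive element $\theta$ of $E$.*

*Proof:* Frobenius elements are dense in $\operatorname{Im}(\rho)$. So we can choose one, $\pi$, at a place $w$ of good reduction and of odd residue characteristic $p\neq\ell$, which has as many distinct eigenvalues on $V$ as $G$ has weights. It is semisimple, and its eigenspaces are the weight spaces of a maximal torus $T$ of $G$.

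As $r$ is odd, $T$ fixes an anisotropic vector $u\in U$. We normalize it by $u^2=\Pi$. The weights of $\Sigma$ are nonzero and have multiplicity one. So $u$ acts on each weight space of $T$ by $0$, $1$ or $-1$. Hence $u=P(\pi)$ for a polynomial $P$ over a CM field $E'\subset\bar{\mathbb Q}_\ell$ containing the eigenvalues of $\pi$.

Both $\dagger$ and complex conjugation send an eigenvalue of $\pi$ to its conjugate. Therefore $\bar P(\pi)=u^\dagger=\varepsilon u$. If $\varepsilon=-1$, we multiply $u$ by a nonzero purely imaginary element of $E'$. In both cases we get $u\in\mathbb Q[\pi]\otimes E$, where $E$ is the real subfield of $E'$, and $q(u)$ is totally positive.

The Galois conjugates of $u$ span $U$. We choose $\sigma_i\in\operatorname{Gal}(K)$ such that the $u_i:=\rho(\sigma_i)u\rho(\sigma_i)^{-1}$ form a basis, and put $w_i:=\sigma_iw$. ∎

**3.3. The Clifford construction.** Let $\lambda$ be the place of $E$ induced by $E\subset\bar{\mathbb Q}_\ell$ and let $F:=E_\lambda$. By Krasner's lemma we can enlarge $E$, keeping it totally real, so that:

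- $\Pi\in\operatorname{End}(A)\otimes E$ and $\sqrt{-1}\in F$;
- $U$ is defined over $F$ and has an orthonormal basis $o_1,\dots,o_r$ over $F$.

From now on $U$ denotes this $F$-form. Let $O$ be the ring of integers of $F$, let $\varpi$ be a uniformizer, and put $\kappa:=|O/\varpi|$ and $d_E:=[E:\mathbb Q]$.

Let $n$ be an odd integer, large in terms of the data chosen so far. The required size is specified in 4.5 and 6.2. Implied constants may depend on $n$. They never depend on the lattices $L$ or on the parameters $j,a,e,t$ used below.

Let $S$ be the sum of eight copies of the Clifford algebra over $\mathbb Q$ with anticommuting generators $\gamma_0,\dots,\gamma_n$, where $\gamma_0^2=\varepsilon$ and $\gamma_i^2=1$ for $i\ge1$. We give $S$ the scalar product in which the monomials are orthonormal. Acting on the left, $\gamma_0$ has adjoint $\varepsilon\gamma_0$ and the other generators are symmetric. Put
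$$\mathcal V:=\Pi(V\otimes E)\otimes_{\mathbb Q}S .$$
This is a Hodge structure with an action of $E$ and a polarization $\psi$. Let $2d$ be its dimension.

We give $E^n$ the sum of squares and put $X:=U\perp F^n$. This space acts on $\mathcal V_\lambda:=\mathcal V\otimes_EF$ by
$$u\mapsto u\otimes\gamma_0,\qquad (x_i)\mapsto1\otimes\textstyle\sum_{i\ge1} x_i\gamma_i.$$
Each $x\in X$ acts as a symmetric operator with square $q(x)$. So we get three groups, all preserving the polarization:

- the $\ell$-adic group $H:=\operatorname{Spin}(X)(F)$, which acts on $\mathcal V_\lambda$;
- the $E$-group $C:=\operatorname{Spin}(E^n)$, which acts on the Hodge structure $\mathcal V$;
- the $E$-group $I_i:=\operatorname{Spin}(Eu_i\perp E^n)$, which by 3.2 acts by quasi-isogenies on the reduction at $w_i$ of the abelian variety defined by $\mathcal V$.

We have $C(F)\subset I_i(F)\subset H$. The groups $C$ and $I_i$ are compact at all real places.

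**3.4. Lattices.** Let $(u_\nu^*)$ be the basis of $U$ dual to $(u_\nu)$. For $\mathbf j=(j_1,\dots,j_r)\in\mathbb Z^r$ put $U_{\mathbf j}:=\sum_\nu O\varpi^{j_\nu}u_\nu^*$. We say that $\mathbf j$ *has level* $j$ if all $j_\nu$ lie in $\{j,j+1\}$. Levels are always assumed large.

Let $\varphi:U\to F^n$ send $o_\nu$ to $\sqrt{-1}$ times the $\nu$-th basis vector. The spaces $X^\pm:=\{u\pm\varphi u\}$ are isotropic and dual to each other. Their orthogonal complement $F^{n-r}$ is hyperbolic. Let $L_0$ be the sum of the lattice $\{(u+\varphi u)/2: u\in U_{\mathbf 0}\}$, its dual in $X^-$, and a unimodular lattice in $F^{n-r}$. Then $L_0$ is unimodular. Put
$$\mathcal L(\mathbf j):=\{L\in H\cdot L_0 : L\cap U=U_{\mathbf j}\}.$$

There is a cocharacter of $\operatorname{Spin}(X)$ with weights $\pm2$ on $X^\pm$ and $0$ on $F^{n-r}$. Let $\alpha\in H$ be its value at $\ell$. For large $t$ we have $\alpha^tL_0\cap U=\ell^{2t}U_{\mathbf 0}$. So $\alpha^tL_0\in\mathcal L(j,\dots,j)$, where $j$ is the valuation of $\ell^{2t}$.

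We choose a self-dual $O_E$-lattice $\Lambda_0\subset\mathcal V$ whose $\lambda$-component is preserved by the stabilizer of $L_0$ in $H$. To obtain it, start from a stable lattice with integral polarization for one copy of the Clifford algebra and apply Zarhin's trick [30]. This is the reason for the eight copies.

For $L=hL_0$, let $\Lambda_L$ be the lattice equal to $h\Lambda_0$ at $\lambda$ and to $\Lambda_0$ elsewhere. It defines a principally polarized abelian variety $J_L$ and a point $y(L)\in\mathcal A_d(\bar K)$. Put $J:=J_{L_0}$.

For $\sigma\in\operatorname{Gal}(K)$, let $g_\sigma$ be the isometry of $X$ which is conjugation by $\rho(\sigma)$ on $U$ and the identity on $F^n$. We enlarge $K$ so that $J$ is defined over $K$ and each $g_\sigma$ preserves $L_0$ and the $U_{\mathbf j}$ with $\mathbf j\in\{0,1\}^r$. Conjugation by $\rho(\sigma)$ induces on $H$ the automorphism defined by $g_\sigma$. So for $c\in C(F)$ and $\mathbf j$ of any level,
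$$\sigma(y(cL))=y(c\,g_\sigma L),\qquad g_\sigma\mathcal L(\mathbf j)=\mathcal L(\mathbf j).\tag{2}$$

Let $\Delta_0$ be the group of elements of $C(E)$ which preserve $\Lambda_0$ away from $\lambda$. It is a cocompact lattice in $C(F)$, and $y(\delta L)=y(L)$ for $\delta\in\Delta_0$. For a set $\mathcal Y$ of points of $\mathcal A_d$, let $m_L(\mathcal Y)$ be the probability that $y(cL)\in\mathcal Y$, where $c$ is uniformly distributed in $\Delta_0\backslash C(F)$.

**3.5. Lemma.** *Let $\mathbf j$ have level $j$. The set $Z(\mathbf j):=\{y(L):L\in\mathcal L(\mathbf j)\}$ has $\ll\kappa^{4j(n+r)^2}$ elements, each of height $\ll j$.*

*Proof:* Let $L\in\mathcal L(\mathbf j)$ and $P:=L\cap F^n$. Then $U_{\mathbf j}\oplus P\subset L\subset U_{\mathbf j}^\vee\oplus P^\vee$. The module $P^\vee/P\cong U_{\mathbf j}^\vee/U_{\mathbf j}$ is killed by $\varpi^{2j+O(1)}$.

Some maximal integral lattice lies between $P$ and $P^\vee$. The maximal lattices of $F^n$ are all isometric, so they form finitely many orbits under $\Delta_0$. After moving $L$ by $\Delta_0$, we therefore have
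$$\varpi^aL_0\subset L\subset\varpi^{-a}L_0,\qquad a=2j+O(1).$$
There are at most $\kappa^{2a(n+r)^2}$ such lattices.

Write $L=hL_0$. The norms of $h^{\pm1}$ on $X$, and hence on $\mathcal V_\lambda$, are at most $\kappa^{O(j)}$. So $J_L$ is related to $J$ by an isogeny of degree $\kappa^{O(j)}$, and 2.4 applies. ∎

**3.6. The $p$-adic families.** Fix $i$ and write $I=I_i$, $w=w_i$. Let $\mathcal R$ be the ring of integers of the completed maximal unramified extension of $K_w$. Each $J_L$ extends to an abelian scheme over $\mathcal R$. Through the $\ell$-power quasi-isogenies, all of them have the same de Rham homology $\mathbb D$ and Hodge filtration $\operatorname{Fil}$.

By rigidity, $\operatorname{Lie}(I)\subset\operatorname{End}(J\otimes\mathcal R/p^2)\otimes\mathbb Q$. This algebra acts on $\mathbb D[1/p]$ by crystalline functoriality. Choose a $\mathbb Q$-basis $\xi_1,\dots,\xi_D$ of $\operatorname{Lie}(I)$ in $p^2\operatorname{End}(J\otimes\mathcal R/p^2)$. We take it so divisible by $p$ that its $\mathbb Z_p$-span $\mathfrak k$ satisfies $[\mathfrak k,\mathfrak k]\subset p\mathfrak k$ and exponentiates into $I(E\otimes\mathbb Q_p)$.

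Put $\mathcal K_e:=\exp(p^{e+1}\mathfrak k)$ and $\mathcal K:=\mathcal K_0$. The map $k(t):=\exp(p\sum t_\nu\xi_\nu)$ identifies $\mathbb Z_p^D$ with $\mathcal K$. It takes classes mod $p^e$ to cosets of the normal subgroup $\mathcal K_e$.

For $k\in\mathcal K$, the filtration $k\operatorname{Fil}$ is Lagrangian and congruent to $\operatorname{Fil}$ mod $p^2$. By Grothendieck–Messing theory [18], it defines a principally polarized lift of $J_L\otimes\mathcal R/p^2$. Let $y(L,k)\in\mathcal A_d(\mathcal R)$ be the corresponding point. Thus $y(L,1)=y(L)$.

Let $\Delta$ be the group of $\delta\in I(E)$ which lie in $\mathcal K$ at $p$ and preserve $\Lambda_0$ at all places other than $\lambda$ and those above $p$.

**3.6.1. Lemma.** **a)** *If $k\in\mathcal K\cap C(E\otimes\mathbb Q_p)$, then $y(L,k)=y(L)$.*

**b)** *If $\delta\in\Delta$, then $y(\delta L,\delta k)=y(L,k)$.*

**c)** *For each $L$ and each nonzero form $s$ over $K$, there is a series $\Phi$ with coefficients bounded as in 2.3 such that $\|s(y(L,k(t)))\|_w=|\Phi(t)|$ for all $t\in\mathbb Z_p^D$.*

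*Proof:* The group $C$ acts on $J$ in characteristic zero, so it preserves $\operatorname{Fil}$. This gives a).

An element $\delta\in\Delta$ is an automorphism of the $p$-divisible group of $J\otimes\mathcal R/p^2$. Away from $p$ it carries $\Lambda_L$ to $\Lambda_{\delta L}$. So it is a polarized isomorphism from $J_L\otimes\mathcal R/p^2$ to $J_{\delta L}\otimes\mathcal R/p^2$. It carries $k\operatorname{Fil}$ to $\delta k\operatorname{Fil}$, which gives b).

For c), apply Grothendieck–Messing theory to the thickenings $(\mathcal R/p^\nu)[t]\to(\mathcal R/p^2)[t]$ and to the filtration $\exp(\sum t_\nu\xi_\nu)\operatorname{Fil}$. We get a morphism $\operatorname{Spf}\mathcal R\langle t\rangle\to\mathbb P^{d'}$ which is constant mod $p^2$. Normalize a homogeneous coordinate which is a unit on it to be $1$, and scale $s$ so that $|s|_w=1$. Then $s$ pulls back to an element $\Psi\in\mathcal R\langle t\rangle$. Take $\Phi(t):=\Psi(pt)$. ∎

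## §4. Equidistribution in the reduction

We keep $i$ fixed, with the notations of 3.6, and put $Y:=Fu_i\perp F^n$. In 4.2 we show that $I(F)$ moves each layer of lattices into the previous one. In 4.4 and 4.5 we show that the orbit of a lattice under $C$ is equidistributed in its orbit under $I$.

**4.1. A splitting.** Let $L\in\mathcal L(\mathbf j)$ and put $x_\nu:=\varpi^{j_\nu}u_\nu^*$. The $x_\nu$ with $\nu\ne i$ span the orthogonal complement of $Y$.

As the $x_\nu$ span a primitive sublattice of $L$, there are $x'_\nu\in L$ with $\langle x_\nu,x'_{\nu'}\rangle=\delta_{\nu\nu'}$. As the level is large, the Gram matrix of the $x_\nu$ vanishes mod $\varpi$. So the $x_\nu$ and $x'_\nu$ span a unimodular sublattice of rank $2r$. Its orthogonal complement $L_1\subset L\cap F^n$ is unimodular of rank $n-r$. We fix a hyperbolic pair $f,f'$ in $L_1$.

Let $\mathbf 1_i$ be the $i$-th basis vector of $\mathbb Z^r$.

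**4.2. Lemma.** *Suppose that $\mathbf j$ and $\mathbf j+\mathbf 1_i$ have level $j$. For each $L\in\mathcal L(\mathbf j+\mathbf 1_i)$ there is $g\in I(F)$ with $gL\in\mathcal L(\mathbf j)$.*

*Proof:* Apply 4.1 to $L$ and put $z:=\varpi^{j_i}u_i^*$. Choose $b\in O$ such that
$$x:=\sum_{\nu\ne i}\langle z,x_\nu\rangle x'_\nu+f+bf'$$
satisfies $q(x)=q(z)$. The map $\iota:U\to X$ which sends $z$ to $x$ and fixes the $x_\nu$ with $\nu\ne i$ is isometric. Pairing with $f'$ shows that $\iota(U_{\mathbf j})$ is primitive in $L$.

By Witt's theorem, $\iota$ extends to an isometry of $X$, which is the identity on $Y^\perp$. After composing on the right with an isometry of $F^n$, we can assume that its determinant and spinor norm are trivial. It then comes from an element $g^{-1}\in I(F)$, and $gL\cap U=g(L\cap\iota U)=U_{\mathbf j}$. ∎

**4.3. Two measures.** Put
$$\mathcal G:=I(F)\times\mathcal K,\qquad\mathcal C:=C(F)\times\big(\mathcal K\cap C(E\otimes\mathbb Q_p)\big).$$
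The groups $\Delta$ and $\Delta\cap\mathcal C$ are cocompact lattices in $\mathcal G$ and $\mathcal C$. Let $\mu$ be the invariant probability measure on $\mathcal X:=\Delta\backslash\mathcal G$. Let $\mu_C$ be the $\mathcal C$-invariant probability measure on $\Delta\backslash\Delta\mathcal C$. By strong approximation, $I(F)$ acts ergodically on $(\mathcal X,\mu)$.

For $a,e\ge0$ put
$$\mathcal N_L(a,e):=\{g\in I(F): gL=L,\ (g-1)L\subset\varpi^aL\}\times\mathcal K_e .$$

**4.4. Lemma.** *Let $L\in\mathcal L(\mathbf j)$, with $\mathbf j$ of level $j$. Suppose that $a\le j/2$ and $p^{ed_E}\le\kappa^{j/2}$. Then every orbit $\mathcal O$ of $\mathcal N_L(a,e)$ in $\mathcal X$ satisfies $\mu_C(\mathcal O)\ll\kappa^{j(r+1)}\mu(\mathcal O)$.*

*Proof:* Write $\mathcal N=\mathcal N_L(a,e)$ and $\mathcal O=\Delta x\mathcal N$. The function $\Delta g\mapsto\sum_{\delta\in\Delta}1_{x\mathcal N}(\delta g)$ is a multiple of $1_{\mathcal O}$. We integrate it against both measures and unfold. Since $\mathcal C$ is the stabilizer of $u_i$ in $\mathcal G$, we get
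$$\frac{\mu_C(\mathcal O)}{\mu(\mathcal O)}\ll\frac{|\Delta u_i\cap x\mathcal Nu_i|}{\operatorname{vol}(\mathcal Nu_i)},\tag{3}$$
where $\operatorname{vol}$ is a fixed invariant measure on $\mathcal G/\mathcal C=\mathcal Gu_i$. Put $P:=L\cap Y$. For $g\in I(F)$ we have
$$gx_i-x_i=\varpi^{j_i}(gu_i-u_i)/2\theta.\tag{4}$$

*The numerator.* Let $z\in Eu_i\perp E^n$ be the difference of two distinct vectors counted in (3). By (4), $q(z)$ is divisible by $\varpi^{2a-2j-O(1)}$ at $\lambda$. It is divisible by $p^{2e-O(1)}$ at the places above $p$. Elsewhere it has bounded denominator. As $q(z)\ne0$, its norm to $\mathbb Q$ is $\gg(\kappa^{a-j}p^{ed_E})^2$.

So the vectors counted are at mutual distance $\gg(\kappa^{a-j}p^{ed_E})^{1/d_E}$ in a Euclidean space of dimension $(n+1)d_E$. They lie in a fixed compact set, and $\kappa^{a-j}p^{ed_E}\le1$. Hence their number is
$$\ll(\kappa^{j-a}p^{-ed_E})^{n+1}.$$

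*The denominator.* The factor at $p$ has volume $\asymp p^{-ed_En}$. To treat the factor at $\lambda$, put $f_1:=x'_i+f-q(x'_i)f'$. Then $f_1,f'$ is a hyperbolic pair in $P$, with $\langle x_i,f_1\rangle=1$ and $\langle x_i,f'\rangle=0$. Write $P=(Of_1\oplus Of')\perp P_0$.

For $z\in\varpi^aP_0$ and $b\in1+\varpi^{a+1}O$, consider the Eichler transformation
$$T_z(v):=v+\langle v,f_1\rangle z-\langle v,z\rangle f_1-q(z)\langle v,f_1\rangle f_1,$$
and the map $D_b$ which multiplies $f_1$ by $b^{-2}$, multiplies $f'$ by $b^2$, and fixes their orthogonal complement. Both lift to the first factor of $\mathcal N$, and
$$D_bT_zx_i-x_i\in(b^2-1)f'+z+Ff_1 .$$

Consider the quadric $\{v\in x_i+Y:q(v)=q(x_i)\}$. At these points the derivative of $q$ along $f_1$ is the unit $b^2$. So the invariant measure of the quadric is there the Haar measure in the remaining coordinates. Hence the orbit of $x_i$ has measure $\gg\kappa^{-an}[P^\vee:P]^{-1/2}$.

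The orthogonal complement of $P$ in $L$ is spanned by the $x_\nu$ with $\nu\ne i$. So $[P^\vee:P]\asymp\kappa^{2j(r-1)}$. By (4), passing from $x_i$ to $u_i$ multiplies measures by $\asymp\kappa^{j(n-1)}$. Thus
$$\operatorname{vol}(\mathcal Nu_i)\gg\kappa^{j(n-r)-an}p^{-ed_En}.$$
So the right side of (3) is $\ll\kappa^{j(r+1)-a}p^{-ed_E}$. ∎

The exponent $r+1$ in 4.4 does not depend on $n$. This allows a spectral gap to overcome the loss.

**4.5. Proposition.** *Suppose that $n$ is large in terms of $r$ and $F$. Let $L$ and $e$ be as in 4.4. Then every $\mathcal N_L(0,e)$-invariant subset $\mathcal T$ of $\mathcal X$ satisfies $|\mu_C(\mathcal T)-\mu(\mathcal T)|\ll2^{-j}$.*

*Proof:* Choose $b\ge1$ such that all $g$ in the support of $\omega$ satisfy $g^{\pm1}\in\varpi^{-b}M_3(O)$. It depends only on $F$. Put $n':=\lfloor(n-r-2)/6\rfloor$. We require
$$n'\ge4b\big(1+(r+1)\log_2\kappa\big).$$

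The lattice $L_1$ of 4.1 has $n'$ mutually orthogonal summands, each spanned by three hyperbolic pairs. The group $SL_3(F)$ acts on the span of each summand by the standard representation and its dual. This gives $n'$ commuting homomorphisms $SL_3(F)\to C(F)$. By ergodicity and 2.2 d), none of their images fixes a nonzero function of mean zero in $L^2(\mathcal X,\mu)$.

Put $\phi:=1_{\mathcal T}-\mu(\mathcal T)$ and $\nu:=\lfloor j/4b\rfloor$. Let $\phi'$ be obtained by averaging $\phi$ against the convolution power $\omega^{*\nu}$ in each of the $n'$ copies. Then $\|\phi'\|_2\le2^{-\nu n'}$. Also $\mu_C(\phi')=\mu_C(\phi)$, because $\mu_C$ is $C(F)$-invariant.

Each $g$ which occurs in this average satisfies $g^{\pm1}L\subset\varpi^{-b\nu}L$. So $\phi'$ is invariant under $\mathcal N_L(2b\nu,e)$, and $2b\nu\le j/2$. By 4.4,
$$|\mu_C(\phi)|\le\mu_C(|\phi'|)\ll\kappa^{j(r+1)}\mu(|\phi'|)\le\kappa^{j(r+1)}2^{-\nu n'}\ll2^{-j}.\qquad ∎$$

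## §5. The extrapolation

We now combine §2 to §4. All places $w_1,\dots,w_r$ are used, one for each coordinate of $\mathbf j$.

**5.1. Theorem.** *There are an integer $j_0$ and a closed subvariety $\mathcal Y$ of $\mathcal A_{d,K}$, of dimension at most $16d_E(n+r)^2$, such that $m_L(\mathcal Y)\ge1/2$ for all $L\in\mathcal L(j,\dots,j)$ with $j\ge j_0$.*

The proof occupies 5.2 to 5.4.

**5.2. The variety $\mathcal Y$.** Take $j_0$ large and such that $Z:=Z(j_0,\dots,j_0)$ is nonempty. This set is Galois stable by (2). Put
$$N:=\lfloor\kappa^{j_0/4d_E}\rfloor .$$
By 2.4.1 and 3.5, we get a set $\mathcal F$ of forms of degree $N$ and of height $\ll Nj_0$ which vanish on $Z$. Let $\mathcal Y$ be their common zero locus in $\mathcal A_{d,K}$.

The forms of degree $N$ span a space of dimension at least $\binom{N+D'}{D'}$ on a component of $\mathcal Y$ of dimension $D'$. So
$$N^{D'}/D'!\le2|Z|\ll\kappa^{4j_0(n+r)^2}.$$
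As $D'\le\dim\mathcal A_d$ is bounded independently of $j_0$, this gives $D'\le16d_E(n+r)^2$ for large $j_0$.

Let $\beta(\mathbf j)$ be the supremum of $1-m_L(\mathcal Y)$ over $L\in\mathcal L(\mathbf j)$, taken to be $0$ if this set is empty. By construction, $\beta(j_0,\dots,j_0)=0$.

**5.3. Key Lemma.** *If $j_0$ is large and $\mathbf j$, $\mathbf j+\mathbf 1_i$ have level $j\ge j_0$, then*
$$\beta(\mathbf j+\mathbf 1_i)\le(1-j^{-2})^{-2}\big(\beta(\mathbf j)+O(2^{-j})\big),$$
*with an implied constant independent of $j_0$.*

*Proof:* We use the notations of §4 for the index $i$. Put $\eta:=j^{-2}$. Let $e$ be maximal with $p^{ed_E}\le\kappa^{j/2}$. Call a point $y$ *small* if $\|s(y)\|_{w_i}\le p^{-\eta p^e}$ for all nonzero $s\in\mathcal F$.

Let $L\in\mathcal L(\mathbf j+\mathbf 1_i)$. By 3.6.1 b), we can define a function on $\mathcal X$ by
$$\mathsf y(\Delta(g,k)):=y(gL,k).$$
Let $x$ be distributed according to $\mu_C$, and let $g\in I(F)$. By 3.6.1 a), the point $\mathsf y(xg)$ has the distribution $m_{gL}$. Here we use that $\Delta\cap\mathcal C$ is commensurable with $\Delta_0$.

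*Step 1: the previous layer gives many zeros.* Let $\mathcal T$ be the union of those orbits of $\mathcal N_L(0,e)$ which contain a point $x$ with $\mathsf y(x)\in\mathcal Y$. By 4.2, choose $g_0\in I(F)$ with $g_0L\in\mathcal L(\mathbf j)$. Then
$$\mu_C(\mathcal Tg_0^{-1})\ge m_{g_0L}(\mathcal Y)\ge1-\beta(\mathbf j).$$
The set $\mathcal Tg_0^{-1}$ is invariant under $\mathcal N_{g_0L}(0,e)$. Applying 4.5 to $g_0L$, we get
$$1-\mu(\mathcal T)\le\beta(\mathbf j)+O(2^{-j}).$$

*Step 2: most points of the new layer are small.* Let $\mathcal T'$ be the set of $x\in\mathcal X$ such that $xk\in\mathcal T$ for a proportion at least $\eta$ of the $k\in\mathcal K$. It is invariant under $\mathcal N_L(0,0)$. By Fubini's theorem,
$$(1-\eta)(1-\mu(\mathcal T'))\le1-\mu(\mathcal T).$$

Let $x=\Delta(g,k_0)\in\mathcal T'$. Then a proportion at least $\eta$ of the cosets of $\mathcal K_e$ in $\mathcal K$ contain an element $k$ with $y(gL,k)\in\mathcal Y$. By 3.6.1 c) and 2.3, every point $y(gL,k)$ with $k\in\mathcal K$ is small. In particular $\mathsf y(x)$ is small.

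Applying 4.5 to $L$ and $\mathcal T'$, we obtain
$$m_L(\text{points which are not small})\le(1-\eta)^{-1}\big(\beta(\mathbf j)+O(2^{-j})\big).\tag{5}$$
This holds for every $L\in\mathcal L(\mathbf j+\mathbf 1_i)$.

*Step 3: small points are zeros.* Let $y\in Z(\mathbf j+\mathbf 1_i)$ lie outside $\mathcal Y$, and choose $s\in\mathcal F$ with $s(y)\ne0$. By (1) and 3.5, the set of $\sigma\in\operatorname{Gal}(K)$ for which $\sigma y$ is small has measure
$$\ll\frac{Nj}{\eta p^e}\ll j^3\kappa^{-j/4d_E}.$$
For large $j_0$ this measure is at most $\eta$. So $\sigma y$ fails to be small for a set of $\sigma$ of measure at least $1-\eta$.

We average this over $y=y(cL)$, with $c\in\Delta_0\backslash C(F)$. By (2),
$$(1-\eta)(1-m_L(\mathcal Y))\le\int_{\operatorname{Gal}(K)}m_{g_\sigma L}(\text{points which are not small})\,d\sigma .$$
As $g_\sigma L\in\mathcal L(\mathbf j+\mathbf 1_i)$, the Lemma follows from (5). ∎

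**5.4. End of the proof of 5.1.** We pass from $(j,\dots,j)$ to $(j+1,\dots,j+1)$ by applying 5.3 for $i=1,\dots,r$ in turn. The product $\prod_{j\ge2}(1-j^{-2})^{-2r}$ converges. So $\beta(j,\dots,j)\ll2^{-j_0}$ for all $j\ge j_0$. This is at most $1/2$ when $j_0$ is large. ∎

## §6. The Hodge structure

In 6.1 we deduce from 5.1 that $H$ lies in a Mumford–Tate group with small simple factors. In 6.2 we see what this implies for $U$. In 6.3 and 6.4 we prove 1.3 and 1.3.1.

Let $\mathcal H$ be the Siegel space of $(\mathcal V,\psi)$. Let $x\in\mathcal H$ be the given Hodge structure. Its Mumford–Tate group is the image of $M$ in $GL(\mathcal V)$.

**6.1. Proposition.** *There is a reductive $\mathbb Q$-subgroup of $GSp(\mathcal V)$ containing the image of $M$ whose Lie algebra $\mathfrak q$ has the following two properties:*

**a)** *$\operatorname{Lie}(H)\subset\mathfrak q\otimes\mathbb Q_\ell$;*

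**b)** *each simple ideal of $\mathfrak q\otimes\mathbb C$ has dimension at most $c_0n^4$, with $c_0$ independent of $n$.*

*Proof: Step 1: a weakly special subvariety.* Put $L^t:=\alpha^tL_0$. By 5.1, we have $m_{L^t}(\mathcal Y)\ge1/2$ for large $t$. Let $W\subset\mathcal Y_{\mathbb C}$ be minimal among the irreducible closed subvarieties with $\limsup_t m_{L^t}(W)>0$.

We restrict $t$ to a sequence along which $m_{L^t}(W)$ tends to a limit $\beta>0$. By minimality, $m_{L^t}(W')\to0$ for every proper closed subset $W'$ of $W$. So the points $y(cL^t)$ lying on $W$ are Zariski dense in it. By 2.2 c), $W$ is weakly special.

*Step 2: branches.* Each self-dual lattice $\Lambda\subset\mathcal V$ defines a uniformization $\operatorname{pr}_\Lambda:\mathcal H\to\mathcal A_d(\mathbb C)$, and $y(L)=\operatorname{pr}_{\Lambda_L}(x)$. A *$\Lambda$-branch* is an irreducible component of $\operatorname{pr}_\Lambda^{-1}(W)$. The pairs consisting of a self-dual lattice and one of its branches are all conjugate under $Sp(\mathcal V)(\mathbb Q)$.

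For each $a\ge0$ there is a proper closed subset $W_a\subset W$ with the following property. Suppose that $\operatorname{pr}_\Lambda(z)\in W\setminus W_a$. Then $z$ lies on only one $\Lambda$-branch. Moreover, this branch is also a $\Lambda'$-branch for every self-dual $\Lambda'$ such that $\ell^a\Lambda\subset\Lambda'\subset\ell^{-a}\Lambda$ and $\operatorname{pr}_{\Lambda'}(z)\in W$.

To see this, take a neat congruence subgroup $\Gamma$ which preserves the finitely many $\Lambda'$. The inverse images $W_{\Lambda'}$ of $W$ in $\Gamma\backslash\mathcal H$ are algebraic, of pure dimension $\dim W$. Let $W_a$ be the image of the singular locus of $W_\Lambda$, together with the images of the intersections of components of $W_\Lambda$ with those $W_{\Lambda'}$ which do not contain them.

Put $\mathcal S_t:=\{c\in C(F):y(cL^t)\in W\setminus W_0\}$. For $c\in\mathcal S_t$, let $\Omega_t(c)$ be the $\Lambda_{cL^t}$-branch through $x$. As $\Delta_0$ fixes $x$, we have $\Omega_t(\delta c)=\delta\Omega_t(c)$ for $\delta\in\Delta_0$.

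*Step 3: for all large $t$, some $\Omega_t(c)$ has a finite orbit under $\Delta_0$.* Suppose that this fails for infinitely many $t$, and restrict to those $t$. Let $\mathcal B$ be the countable set of all branches with infinite orbit.

The representation of $C(F)$ on $L^2(\Delta_0\backslash(C(F)\times\mathcal B))$ is a sum of spaces $L^2(\Delta'\backslash C(F))$, with $\Delta'$ of infinite index in $\Delta_0$. So it has no nonzero invariant vector. Let $SL_3(F)\to C(F)$ be defined by three hyperbolic pairs in $F^{n-r}$. Its image commutes with $\alpha$. By 2.2 d), it has no nonzero invariant vector either.

Let $\phi_t$ be the characteristic function of $\{(c,\Omega_t(c)):c\in\mathcal S_t\}$. Then $\|\phi_t\|^2\to\beta$. Fix $\nu\ge1$ and let $g$ lie in the support of $\omega^{*2\nu}$. As $g$ commutes with $\alpha$, the lattices $\Lambda_{cL^t}$ and $\Lambda_{cgL^t}$ are at bounded distance from each other. By Step 2, there is an $a$ independent of $t$ such that $\Omega_t(cg)=\Omega_t(c)$ whenever $c,cg\in\mathcal S_t$ and $y(cL^t)\notin W_a$. Since $m_{L^t}(W_a)\to0$, we get
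$$4^{-\nu}\|\phi_t\|^2\ge(\omega^{*2\nu}\phi_t,\phi_t)=(\omega^{*2\nu}1_{\mathcal S_t},1_{\mathcal S_t})-o(1)=\|\omega^{*\nu}1_{\mathcal S_t}\|^2-o(1)\ge\beta^2-o(1).$$
Here the terms involving $1_{\mathcal S_t}$ are computed in $L^2(\Delta_0\backslash C(F))$. So $4^{-\nu}\ge\beta$ for every $\nu$, a contradiction.

*Step 4: a group normalized by $H$.* For large $t$, choose $c_t$ as in Step 3. Let $\mathfrak q_t$ be the Lie algebra of the generic Mumford–Tate group of $\Omega_t(c_t)$. This group contains the image of $M$. It is normalized by a subgroup of finite index of $\Delta_0$. By strong approximation such a subgroup is Zariski dense in $\operatorname{Res}_{E/\mathbb Q}C$. So this last group normalizes $\mathfrak q_t$.

Let $\tau_t\in\wedge^\bullet\operatorname{End}(\mathcal V)$ generate the top exterior power of $\mathfrak q_t\cap\operatorname{End}(\Lambda_{c_tL^t})$. It is fixed by the semisimple group $\operatorname{Res}_{E/\mathbb Q}C$. It is also fixed by the reductive group with Lie algebra $\mathfrak q_t$, so it is a Hodge class for $x$.

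The form induced by $\psi$ is definite on real Hodge classes. By Step 2, its value on $\tau_t$ does not depend on $t$. So the $\tau_t$ are bounded at the real place. They are integral away from $\ell$ with respect to $\Lambda_0$.

At $\ell$, the vectors $\alpha^{-t}\tau_t=(c_t\alpha^t)^{-1}\tau_t$ are integral. Let $\zeta\in C(F)$ be the product of the first $r+1$ basis vectors of $F^n$. It interchanges $X^+$ and $X^-$, so $\zeta\alpha\zeta^{-1}=\alpha^{-1}$. Hence the vectors $\alpha^t\tau_t=\zeta\alpha^{-t}\tau_t$ are also $\ell$-adically bounded.

The operator $\alpha$ is diagonalizable over $\mathbb Q_\ell$, and its eigenvalues are powers of $\ell$. So the component of $\tau_t$ for the eigenvalue $1$ is bounded, and the other components tend to $0$. Therefore the $\tau_t$ lie in a finite set. A value $\tau$ which occurs infinitely often satisfies $\alpha\tau=\tau$. Let $\mathfrak q$ be the corresponding Lie algebra.

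Identify $\operatorname{Lie}(H)$ with $\wedge^2X$. The Lie algebra of the stabilizer of $\tau$ in $H$ contains $\wedge^2F^n$. It also contains the tangent vector of the cocharacter defining $\alpha$, which is a nonzero multiple of $\sum_\nu o_\nu\wedge\varphi(o_\nu)$. Taking brackets with $\varphi(o_\nu)\wedge z$, for $z\in F^{n-r}$, we see that it contains all $o_\nu\wedge z$. These elements and $\wedge^2F^n$ generate $\wedge^2X$. So $\operatorname{Lie}(H)$ normalizes $\mathfrak q\otimes\mathbb Q_\ell$.

*Step 5: conclusion.* By Step 4, the intersection of $\operatorname{Lie}(H)$ with $\mathfrak q\otimes\mathbb Q_\ell$ is an ideal of the simple $\mathbb Q_\ell$-Lie algebra $\operatorname{Lie}(H)$. The Lie algebra of $G$ acts through $\mathfrak q\otimes\mathbb Q_\ell$. It normalizes $\operatorname{Lie}(H)$, and it does not centralize it because it acts nontrivially on $U$. So $[\operatorname{Lie}(G),\operatorname{Lie}(H)]$ is nonzero and lies in this intersection. This proves a).

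For b) we use the decomposition $Q_1\times Q_2$ of 2.2 c). The group $Q_2$ is a quotient of $M$, so its dimension is bounded independently of $n$. Each complex simple factor of $Q_1$ has the dimension of a noncompact real simple factor. The hermitian domain of the latter has complex dimension $D'\le\dim W$. So the factor has dimension at most $D'^2+2D'$. As $\dim W\le16d_E(n+r)^2$, this proves b). ∎

**6.2. Proposition.** *There is a decomposition of $\Sigma\otimes V'$ into $M$-submodules such that, on each summand, the image of $\mathfrak b$ is an ideal of the image of $\mathfrak m$.*

*Proof:* We require $n>10$ and $\binom n5>c_0n^4$. Fix an isomorphism $\bar{\mathbb Q}_\ell\cong\mathbb C$. It gives a real embedding of $E$. The corresponding summand of $\mathcal V\otimes\mathbb C$ is $V_1\otimes S$, where $V_1:=\Sigma\otimes V'$. We extend endomorphisms of this summand by zero on the other summands.

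Put $\beta_i:=\gamma_0\gamma_i$ for $1\le i\le n$. These operators anticommute and have square $-\varepsilon$. By 6.1 a), $\mathfrak q_{\mathbb C}$ contains the elements $u\otimes\beta_i$ for $u\in U_{\mathbb C}$. It also contains the Lie algebra $\mathfrak c\cong\mathfrak{so}_n$ spanned by the $1\otimes\beta_i\beta_{i'}$ with $i\ne i'$. Put
$$\mathcal U:=\{a\in\operatorname{End}(V_1):a\otimes\beta_1\in\mathfrak q_{\mathbb C}\}.$$
Brackets with $\mathfrak c$ show that $a\otimes\beta_i\in\mathfrak q_{\mathbb C}$ for all $a\in\mathcal U$ and all $i$.

The space $\mathcal U$ contains $U_{\mathbb C}$ and is normalized by $M$. The algebra $\mathfrak q\subset\mathfrak{gsp}(\mathcal V)$ is real and is normalized by the Weil operator. So $\mathfrak q_{\mathbb C}$ is stable under the adjoint for the Hodge metric. On $V_1\otimes S$ this metric is a tensor product. Hence $\mathcal U$ is stable under the adjoint as well.

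Let $a,b\in\mathcal U$. We have $[a\otimes\beta_1,a\otimes\beta_2]=2a^2\otimes\beta_1\beta_2$. Take the bracket of $b\otimes\beta_3$ with this element, and then with the analogous element $2a^2\otimes\beta_4\beta_5$. We get
$$[a^2,[a^2,b]]\otimes\beta_1\beta_2\beta_3\beta_4\beta_5\in[\mathfrak q_{\mathbb C},\mathfrak q_{\mathbb C}].$$
If this element is nonzero, it generates the irreducible $\mathfrak c$-module $\wedge^5\mathbb C^n$. As $\mathfrak c\subset\mathfrak q_{\mathbb C}$, this module embeds in a simple ideal of $\mathfrak q_{\mathbb C}$. That contradicts 6.1 b). So $[a^2,[a^2,b]]=0$.

If $a$ is hermitian, then $\operatorname{ad}(a^2)$ is semisimple, and so $[a^2,b]=0$. The hermitian elements form a real structure on $\mathcal U$. So $[a^2,b]=0$ for all $a,b\in\mathcal U$. By polarization, every anticommutator of elements of $\mathcal U$ lies in the center $\mathcal Z$ of the associative algebra generated by $\mathcal U$.

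This algebra is stable under the adjoint, so $\mathcal Z$ is a product of copies of $\mathbb C$. The connected group $M$ normalizes $\mathcal Z$, and therefore centralizes it.

For $a\in\mathcal U$, the element
$$a-\tfrac\varepsilon2\sum_\nu(ao_\nu+o_\nu a)\,o_\nu$$
anticommutes with each $o_\nu$. As $r$ is odd, it anticommutes with $o_1\cdots o_r$, which is a nonzero scalar on $V_1$. So it is zero, and $\mathcal U\subset\mathcal Z\cdot U_{\mathbb C}$.

Let $z$ be a minimal idempotent of $\mathcal Z$. Then $zV_1$ is an $M$-submodule, and $zU_{\mathbb C}=z\,\mathcal U$ is normalized by $M$. So $M$ normalizes the span $z\mathfrak b$ of the commutators of $zU_{\mathbb C}$. The submodules $zV_1$ give the required decomposition. ∎

**6.3. Proof of 1.3.** Let $\mathfrak m_1$ be a simple ideal of $\mathfrak m$ to which $\mathfrak b$ projects nontrivially. The space $V\otimes\bar{\mathbb Q}_\ell$ is the sum of the $M$-submodule $V_0$ and of the summands of 6.2. Choose one of these submodules on which $\mathfrak m_1$ acts nontrivially.

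Then $\mathfrak m_1$ is a direct factor of the image of $\mathfrak m$ on this submodule, and the image of $\mathfrak b$ projects nontrivially to it. In particular the submodule is not $V_0$. By 6.2, the image of $\mathfrak b$ is a simple ideal, so it equals $\mathfrak m_1$. This proves a).

Now let $\mathfrak m_1$ be any simple ideal of $\mathfrak m$. Suppose that all simple ideals of $\mathfrak g$ project to zero in it. By 2.2 a), the center of $\mathfrak g$ lies in $\operatorname{End}(A)\otimes\bar{\mathbb Q}_\ell$, which commutes with $\mathfrak m$. So $\mathfrak m_1$ commutes with all of $\mathfrak g$. By 2.2 a) again, it lies in $\operatorname{End}(A)\otimes\bar{\mathbb Q}_\ell$ and commutes with itself. This is absurd.

So under the hypothesis of b), part a) shows that every simple ideal of $\mathfrak m$ is of type $B$. Part b) now follows from 2.2 b) and a). ∎

**6.4. Proof of 1.3.1.** If $\operatorname{End}(A_{\bar K})=\mathbb Z$, then $V\otimes\bar{\mathbb Q}_\ell$ is a tensor product of minuscule representations of the simple ideals of $\mathfrak g$. A minuscule representation of a classical simple Lie algebra of rank $m$ has dimension at most $2^m$. Equality holds only for the spin representation of $B_m$. So a) follows from 1.3 b).

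For b) we use [24, Theorem 5.13]. For a density one set of primes $\ell$, the pair $(G,V\otimes\mathbb Q_\ell)$ comes from a group over $\mathbb Q$ with $\mathbb Q$-simple derived group and an absolutely irreducible representation. For such an $\ell$, the representation is a tensor product of $s$ minuscule representations of the same type and dimension. As it is symplectic, $s$ is odd and each factor is symplectic.

If $s>1$, the hypothesis on $t$ forces the factors to have dimension $2$ or $4$. They are then of type $B_1$ or $B_2$, and 1.3 b) applies.

If $s=1$, we list the symplectic minuscule representations of dimension $2^t$. No exterior power occurs, since $\binom{2\nu}{\nu}$ is not a power of $2$ for $\nu>1$. A half-spin representation of $D_{t+1}$ is symplectic only when $t\equiv1$ mod $4$, which is excluded. For the standard representation of type $C$ we have $G=GSp(V)_{\mathbb Q_\ell}=M_{\mathbb Q_\ell}$. For the spin representation of $B_t$, Theorem 1.3 b) applies. In all cases the conjecture holds at this $\ell$, and so at all primes by 2.2 a).

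For c), the conjecture is known unless $A_{\bar K}$ has a four-dimensional isogeny factor with endomorphism ring $\mathbb Z$ (see [20], [15] and the summary in [6]). Such a factor is covered by b) with $t=3$. Its product with an elliptic curve is covered by [28, Theorem 1.3.7], since only the types $A_1$ and $C_4$ occur. ∎

## References

[1] B. Bekka, P. de la Harpe and A. Valette, *Kazhdan's property (T)*, Cambridge Univ. Press, 2008

[2] E. Bombieri and J. Vaaler, *On Siegel's lemma*, Invent. Math. **73**, 11–32 (1983)

[3] J.-B. Bost, *Algebraic leaves of algebraic foliations over number fields*, Publ. Math. IHÉS **93**, 161–221 (2001)

[4] A. Cadoret and B. Moonen, *Integral and adelic aspects of the Mumford–Tate conjecture*, J. Inst. Math. Jussieu **19** (2020); arXiv:1508.06426

[5] V. Cantoral Farfán, *A survey around the Hodge, Tate and Mumford–Tate conjectures for abelian varieties*, arXiv:1602.08354

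[6] V. Cantoral Farfán and J. Commelin, *The Mumford–Tate conjecture implies the algebraic Sato–Tate conjecture of Banaszak and Kedlaya*, arXiv:1905.04086

[7] F. Charles, *On the Picard number of K3 surfaces over number fields*, Algebra Number Theory **8**, 1–17 (2014)

[8] P. Deligne, *La conjecture de Weil pour les surfaces K3*, Invent. Math. **15**, 206–226 (1972)

[9] Z. Dvir, S. Kopparty, S. Saraf and M. Sudan, *Extensions to the method of multiplicities, with applications to Kakeya sets and mergers*, SIAM J. Comput. **42**, 2305–2328 (2013)

[10] M. Einsiedler, G. Margulis and A. Venkatesh, *Effective equidistribution for closed orbits of semisimple groups on homogeneous spaces*, Invent. Math. **177**, 137–212 (2009)

[11] J. Ellenberg and A. Venkatesh, *Local-global principles for representations of quadratic forms*, Invent. Math. **171**, 257–279 (2008)

[12] G. Faltings, *Endlichkeitssätze für abelsche Varietäten über Zahlkörpern*, Invent. Math. **73**, 349–366 (1983)

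[13] G. Faltings and C.-L. Chai, *Degeneration of abelian varieties*, Springer, 1990

[14] R. Howe and C. Moore, *Asymptotic properties of unitary representations*, J. Funct. Anal. **32**, 72–96 (1979)

[15] D. Lombardo, *On the $\ell$-adic Galois representations attached to nonsimple abelian varieties*, Ann. Inst. Fourier **66** (2016); arXiv:1402.1478

[16] K. Madapusi Pera, *Integral canonical models for spin Shimura varieties*, Compositio Math. **152**, 769–824 (2016)

[17] D. Masser and G. Wüstholz, *Isogeny estimates for abelian varieties, and finiteness theorems*, Ann. of Math. **137**, 459–472 (1993)

[18] W. Messing, *The crystals associated to Barsotti–Tate groups*, Lecture Notes in Math. **264**, Springer, 1972

[19] B. Moonen, *Linearity properties of Shimura varieties, I*, J. Algebraic Geom. **7**, 539–567 (1998)

[20] B. Moonen and Yu. Zarhin, *Hodge classes and Tate classes on simple abelian fourfolds*, Duke Math. J. **77**, 553–581 (1995)

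[21] D. Mumford, *A note of Shimura's paper "Discontinuous groups and abelian varieties"*, Math. Ann. **181**, 345–351 (1969)

[22] J. Oesterlé, *Réduction modulo $p^n$ des sous-ensembles analytiques fermés de $\mathbb Z_p^N$*, Invent. Math. **66**, 325–341 (1982)

[23] O. T. O'Meara, *Introduction to quadratic forms*, Springer, 1963

[24] R. Pink, *$\ell$-adic algebraic monodromy groups, cocharacters, and the Mumford–Tate conjecture*, J. reine angew. Math. **495**, 187–237 (1998)

[25] V. Platonov and A. Rapinchuk, *Algebraic groups and number theory*, Academic Press, 1994

[26] R. Richard and A. Yafaev, *Generalised André–Pink–Zannier conjecture for Shimura varieties of abelian type*, Publ. Math. IHÉS (2025); arXiv:2111.11216

[27] A. Vasiu, *Surjectivity criteria for $p$-adic representations, Part I*, Manuscripta Math. **112**, 325–355 (2003)

[28] A. Vasiu, *Some cases of the Mumford–Tate conjecture and Shimura varieties*, Indiana Univ. Math. J. **57**, 1–75 (2008)

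[29] J. Xie and Z. Yang, *Faltings' isogeny theorem via equidistribution*, arXiv:2609.10302

[30] Yu. Zarhin, *A finiteness theorem for unpolarized abelian varieties over number fields with prescribed places of bad reduction*, Invent. Math. **79**, 309–321 (1985)
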